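\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
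\newcommand{\cR}{\mathcal{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\nil}{\mathrm{nil}}
\DeclareMathOperator{\ParHom}{ParHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Betti numbers of $\U(p,q)$-character varieties]{Betti numbers of
$\U(p,q)$-character varieties of punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Representations of a punctured surface group in $\U(p,q)$ with
prescribed elliptic monodromy correspond to parabolic Higgs bundles for
a quiver with an oriented cycle. The topology of their moduli spaces
changes with the monodromy and with the Toledo invariant. We compute the
Betti numbers for generic elliptic monodromy, in every rank, genus and
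Toledo invariant, for both $\U(p,q)$ and $\SU(p,q)$. The answer is
extracted from a sum of explicit products over signed Young diagrams. It
is the counterpart, for these real forms, of the formula of Hausel,
Letellier, Rodriguez-Villegas and Mellit. The same formula applies to
moduli spaces of complex variations of Hodge structure. The main tool is
a cut-off function on vector bundles whose constant term is a product.
\end{abstract}

\maketitle

\section{Introduction}

One of the first uses of Higgs bundles was to compute the Betti numbers
of a character variety \cite{hitchin}. For $\GL(n,\C)$ and generic
semisimple monodromy this problem is now solved. Hausel, Letellier and
Rodriguez-Villegas \cite{hlrv} conjectured that the answer, for any
genus and any number of punctures, is governed by a single sum of
products over Young diagrams, and Mellit \cite{mellit1,mellit2} proved
this, building on work of Schiffmann \cite{schiffmann}. Much less is
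known for non-compact real forms. The most studied case is $\U(p,q)$,
whose Higgs bundles are quiver bundles for the oriented cycle with two
vertices. Here Morse theory and wall crossing have given the connected
components for closed surfaces \cite{bgg,bggh} and in many parabolic
cases \cite{glm}, as well as Betti numbers for $\U(2,1)$ and $\SU(2,1)$
\cite{gothen,logares,ww}. Gothen and Nozad \cite{gn} asked how far wall
crossing can be carried for quivers with oriented cycles, and showed
that twisted $\U(p,q)$-Higgs moduli spaces keep their birational type in
a range of the stability parameter.

Our purpose is to find the analogue for $\U(p,q)$ of the formula of
\cite{hlrv,mellit2}. Such a formula cannot have quite the same shape.
The Betti numbers of the complex character variety depend only on the
multiplicities of the eigenvalues at the punctures. Those of the real
one depend on the Toledo invariant and jump when the eigenvalues cross a
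wall. We shall see that all chambers are nevertheless described by one
sum of products, placed in a non-commutative algebra.

Let $X$ be a compact Riemann surface of genus $g\geq0$ and let
$D\subset X$ be finite and non-empty. For $x\in D$ fix an elliptic
conjugacy class of $\U(p,q)$. It is given by its eigenvalues
$\exp(2\pi i\alpha_{x,j})$, where
$0\leq\alpha_{x,1}<\alpha_{x,2}<\dots<1$, and by the signatures
$(n_{0,x,j},n_{1,x,j})$ of its eigenspaces. We assume that the product
of the determinants is $1$ and that the classes are \emph{generic}: if
$0<p'+q'<p+q$, and one selects at each puncture $p'$ eigenvalues of
positive type and $q'$ of negative type, then the product of the
selected eigenvalues is not $1$. Conjugacy classes of representations of
$\pi_1(X\setminus D)$ with this local monodromy form a manifold. The
Toledo invariant $\tau$ divides it into open and closed pieces
$\cR_\gamma$, which we label by \emph{types}
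$\gamma=(p,q,d_0,d_1,(n_{c,x,j}))$, where the integers $d_0,d_1$ satisfy
\[
 \frac{\tau}{2}=d_0+\sum_{x,j}\alpha_{x,j}n_{0,x,j}
 =-d_1-\sum_{x,j}\alpha_{x,j}n_{1,x,j}.
\]
Write $\gamma(N)$ for the type with degrees $d_0+Np$ and $d_1+Nq$.

A signed Young diagram $\lambda$ of signature $(p,q)$ has $p$ boxes of
colour $0$ and $q$ boxes of colour $1$, alternating along each row. In
Section~\ref{sec:diagrams} we attach to it, by elementary counts of
boxes, an integer $E(\lambda)$, two monomials $a_u,b_u$ in
$t^{\pm2},z_0,z_1$ for each box $u$, and a polynomial $H_\lambda(n_x)$
for each puncture. Let $\Omega_\gamma$ be the coefficient of
$z_0^{d_0}z_1^{d_1}$ in
\begin{equation}\label{eq:intro}
 \sum_\lambda t^{2(g-1)E(\lambda)}
 \prod_{u\in\lambda}
 \frac{(1+ta_u)^g(1+t^{-1}b_u)^g}{(1-a_u)(1-b_u)}
 \prod_{x\in D}H_\lambda(n_x).
\end{equation}
We write $\mu$ for the parabolic slope, $\chi_0,\chi_1$ for the
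Riemann--Roch forms \eqref{eq:chi}, and
$\langle\ ,\ \rangle=\chi_1-\chi_0$. The compactly supported Poincar\'e
polynomial is denoted by $P_c$. We prove the following (see
Theorem~\ref{thm:main} and Proposition~\ref{prop:torsion}).

\begin{thma}
For generic elliptic classes $H^*(\cR_\gamma,\Z)$ is torsion free and,
for all large $N$,
\[
 P_c(\cR_\gamma)=(t^2-1)\,t^{-2\chi_1(\gamma,\gamma)}
 \sum(-1)^{k-1}\,t^{2\sum_{i<j}\langle\gamma_i,\gamma_j\rangle}\,
 \Omega_{\gamma_1}\cdots\Omega_{\gamma_k}.
\]
The sum, which is finite, is over all ways of writing
$\gamma(N)=\gamma_1+\dots+\gamma_k$ with non-zero types $\gamma_i$ such
that $\mu(\gamma_1+\dots+\gamma_j)<N$ for $j<k$.
\end{thma}

In particular, the formula decides whether a representation with given
local monodromy and Toledo invariant exists. Its leading coefficient is
the number of connected components, and its constant term is the number
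of compact ones.

When the classes lie in $\SU(p,q)$, let $\cR^0_\gamma\subset\cR_\gamma$
be the space of representations in $\SU(p,q)$. For $e\geq1$ modify
\eqref{eq:intro} as follows. Keep only the diagrams whose row lengths are
all divisible by $e$, and insert a factor
$(1-a_u)(1-t^2a_u)/(1+ta_u)^2$ for each box $u$ whose place in its row,
counted from $1$, is not a multiple of $e$. Let $P^{(e)}_\gamma$ be the
resulting right hand side in Theorem~A.

\begin{thmb}
Let $J_{2g}(e)$ be the number of elements of order $e$ in
$(\mathbb{Q}/\Z)^{2g}$. For generic elliptic classes in $\SU(p,q)$ and
all large $N$,
\[
 P_c(\cR^0_\gamma)=(1+t)^{-2g}\sum_{e\mid p+q}J_{2g}(e)\,P^{(e)}_\gamma .
\]
\end{thmb}

We prove both results for oriented cycles of any length $m\geq2$. Long
cycles give the Betti numbers of moduli spaces of complex variations of
Hodge structure (Corollary~\ref{cor:vhs}). One puncture with scalar
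monodromy gives the coprime moduli spaces on a closed surface. The
twisted moduli spaces of \cite{gn} are covered for generic $\alpha$ with
$|\alpha|<\deg(L)-(2g-2)$ (Remark~\ref{rem:gn}).

The closest earlier work is that of Mozgovoy and Schiffmann \cite{ms},
who count semistable bundles for cyclic quivers over a finite field,
including $\U(p,q)$-Higgs bundles, without parabolic structure. Their
answer is expressed through Schiffmann's truncated Eisenstein series,
which are not products. We take from \cite{schiffmann,ms} the strategy of
passing to nilpotent maps by Serre duality and sorting these by Jordan
type. For $\GL(n,\C)$ the step to a product formula and the contribution
of the punctures are the subjects of \cite{mellit1} and \cite{mellit2};
see also \cite{fss}. Both rest on Macdonald polynomials and the
plethystic logarithm, and so on a commutativity which fails here. In
another direction, Do \cite{do} extended the recursion for chains of
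\cite{ghs,gh} to parabolic chains, and individual cases of Theorem~A can
in principle be worked out from such recursions.

The new ingredient is to change the truncation \emph{before} counting.
We replace the characteristic function of non-negative vector bundles by
a function $\ell$ with the same behaviour at infinity and with a product
for its constant term. The shape of this product was suggested by
\cite{mellit1}. The count then gives \eqref{eq:intro} directly, and the
local factors $H_\lambda$ appear as coloured versions of the sums of
Haglund, Haiman and Loehr \cite{hhl}.

Section~\ref{sec:basic} introduces the moduli spaces and the terms of
the formula. In Section~\ref{sec:trunc} we show that, over a finite
field, the choice of truncation does not affect the count of semistable
objects. The function $\ell$ is constructed in Section~\ref{sec:cutoff},
and the corresponding count is carried out in Section~\ref{sec:count}.
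Theorems A and B are deduced in Section~\ref{sec:betti}.

\section{Definitions and basic results}\label{sec:basic}

\subsection{Cyclic parabolic Higgs bundles}
Let $X$ be a smooth projective geometrically connected curve of genus
$g$ over a field, with canonical bundle $K$. Let $D$ be a non-empty
finite set of rational points, with weights $\alpha_{x,j}$ as above. A
\emph{parabolic bundle} is a vector bundle $E$ with filtrations
$E_x=E_x^1\supseteq E_x^2\supseteq\dots\supseteq0$ for $x\in D$, where
$E_x^j/E_x^{j+1}$ has weight $\alpha_{x,j}$ and may be zero. Maps
preserving the filtrations form a vector bundle $\ParHom(E,E')$.
Subbundles and quotients carry the induced filtrations, and the
resulting short exact sequences split locally.

Fix $m\geq2$ and call the elements of $\Z/m$ \emph{colours}. The
\emph{type} of a graded parabolic bundle $E=\bigoplus_{c\in\Z/m}E_c$ is
$\gamma=(r_c,d_c,n_{c,x,j})$, where $r_c$ and $d_c$ are the rank and
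degree of $E_c$, and $n_{c,x,j}$ is the multiplicity of $\alpha_{x,j}$
in $E_c$. Its \emph{rank} is $\sum r_c$ and its \emph{slope} is
\[
 \mu(\gamma)=\frac{\sum d_c+\sum\alpha_{x,j}n_{c,x,j}}{\sum r_c}.
\]
The type $\gamma(N)$ is obtained by replacing $d_c$ with $d_c+Nr_c$. The
bundle $\cH^k(E,E')=\bigoplus_c\ParHom(E_c,E'_{c+k})$ has Euler
characteristic
\begin{equation}\label{eq:chi}
 \chi_k(\gamma,\gamma')=\sum_c\Bigl((1-g)r_cr'_{c+k}+r_cd'_{c+k}
 -d_cr'_{c+k}-\sum_{x}\sum_{j>j'}n_{c,x,j}n'_{c+k,x,j'}\Bigr).
\end{equation}
For plain vector bundles we write $\chi(B,B')=\chi(B^\vee\otimes B')$.

\begin{definition}
A \emph{cyclic Higgs bundle} is a pair $\cE=(E,\varphi)$ with
$\varphi\in H^0(\cH^1(E,E)^\vee\otimes K)$. Thus $\varphi$ consists of
maps $E_c\to E_{c-1}\otimes K(D)$ whose residues strictly raise the
weight. It is \emph{(semi)stable} if every proper non-zero graded
$\varphi$-invariant subbundle has slope $<(\leq)\ \mu(E)$. A non-zero
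type is \emph{generic} if it is not the sum of two non-zero types of the
same slope.
\end{definition}

Morphisms from $\cE$ to $\cE'$, and extensions of $\cE$ by $\cE'$, are
given by $\HH^0$ and $\HH^1$ of the complex
\begin{equation}\label{eq:complex}
 C^\bullet(\cE,\cE')\colon\quad
 \cH^0(E,E')\longrightarrow\cH^1(E',E)^\vee\otimes K,
 \qquad f\mapsto\varphi'f-f\varphi .
\end{equation}
Its Euler characteristic is
$\chi_0(\gamma,\gamma')+\chi_1(\gamma',\gamma)$. By Serre duality,
$\HH^2$ is dual to the space of maps $E'\to E$ which raise the colour by
one and commute with the Higgs fields.

\subsection{The moduli space}
In this subsection and the next the ground field is $\C$. Let
$\cM_\gamma$ be the moduli space of semistable cyclic Higgs bundles of
type $\gamma$, and let $\cM^0_\gamma$ be a fibre of
$\det\colon\cM_\gamma\to\Pic^{\sum d_c}(X)$.

\begin{proposition}\label{prop:moduli}
Let $\gamma$ be generic. Then $\cM_\gamma$ is a smooth fine moduli
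space, empty or of pure dimension
$1-\chi_0(\gamma,\gamma)-\chi_1(\gamma,\gamma)$. Both $\cM_\gamma$ and
$\cM_\gamma^0$ are stratified by affine space bundles over smooth
projective varieties, and their Betti numbers do not depend on the
complex structure of $(X,D)$.
\end{proposition}

\begin{proof}
By genericity semistable objects are stable, and we may take the weights
to be rational. A generic type is not invariant under a non-zero shift
of the colours, since it would then be a sum of shifts of a single type.
So between stable objects of type $\gamma$ there are no non-zero
morphisms which shift the colour. This has two consequences. First,
$\HH^2$ of \eqref{eq:complex} vanishes for any two such objects, which
gives smoothness and the dimension. Second, the underlying ungraded
parabolic Higgs bundle is simple. It is also polystable, because its
Harder--Narasimhan filtration and its socle are graded. Hence it is
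stable.

The space $\cM_\gamma$ is obtained by applying Yokogawa's construction
\cite{yokogawa} to graded objects. By Luna's theorem \cite{luna} it is
finite over the moduli space of parabolic Higgs bundles, so its Hitchin
map is proper. There is a universal family because the integers $r_c$,
$d_c$, $n_{c,x,j}$ have no common factor. For the action of $\C^*$
scaling $\varphi$, all limits at $0$ exist and the fixed locus is
projective. The Bia{\l}ynicki-Birula decomposition gives the
stratification. In a family of pointed curves the fixed loci are smooth
and projective over the base, which gives the last statement.
\end{proof}

\begin{proposition}\label{prop:torsion}
If $\gamma$ is generic, then $H^*(\cM_\gamma,\Z)$ is torsion free.
\end{proposition}

\begin{proof}
We use the diagonal argument of Beauville \cite{beauville} and Markman
\cite{markman}. A fixed point of $\C^*$ has a $\Z$-grading which refines
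the colours. So a fixed component $F$ is itself a component of some
$\cM_{\gamma'}$, for a larger $m$ and a generic $\gamma'$. On
$F\times F$ the complex \eqref{eq:complex} has $\HH^2=0$, and its
$\HH^0$ is non-zero exactly on the diagonal, where $\HH^1$ is the
tangent space. By the Porteous formula the class of the diagonal is a
Chern class of the negative of its hypercohomology.

Since the topological $K$-theory of $X$ is free, this hypercohomology is
a sum of external products of classes in $K^*(F)$. These classes are
pulled back from Grassmannians and unitary groups, which have torsion
free cohomology. Hence the class of the diagonal has the form
$\sum\xi_i\times\xi_i'$ with $\xi_i,\xi'_i\in H^*(F,\Z)$. The identity
of $H^*(F,\Z)$ is therefore $\xi\mapsto\sum\pm(\int\xi\xi_i)\xi_i'$,
and this map kills torsion.

Finally, the connecting maps in $H_c^*(\,\cdot\,,\Z)$ for the
stratification vanish rationally, by purity, and take values in free
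groups. So they vanish, and the result follows by Poincar\'e duality.
\end{proof}

\subsection{Character varieties}
We use the non-abelian Hodge correspondence in the following form; see
\cite{simpson} for $\GL(n,\C)$ and \cite{glm,bgm} for real groups.

\begin{theorem}\label{thm:nah}
Let $m=2$ and let $\gamma$ be a generic type with $(r_0,r_1)=(p,q)$ and
$\mu(\gamma)=0$. With the appropriate sign conventions for the monodromy
and for $\tau$, the space $\cR_\gamma$ is homeomorphic to $\cM_\gamma$.
If the classes lie in $\SU(p,q)$, then $\cR^0_\gamma$ is homeomorphic to
$\cM^0_\gamma$.
\end{theorem}

For $\mu(\gamma)=0$, genericity of $\gamma$ is exactly the condition on
the eigenvalues stated in the introduction.

\subsection{The quantum torus}
From now on we fix $n$ and consider only ranks $\leq n$. Let $\LL$ be an
invertible element of a commutative ring. We consider series
$Z=\sum Z_\gamma\bx^\gamma$ on whose support the degrees $d_c$ are
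bounded below, and multiply them by the rule
\[
 \bx^\gamma\bx^{\gamma'}=\LL^{\langle\gamma,\gamma'\rangle}
 \bx^{\gamma+\gamma'},\qquad\langle\ ,\ \rangle=\chi_1-\chi_0,
\]
discarding terms of rank $>n$. A series with constant term $1$ is
uniquely a product, with $\mu$ increasing from left to right, of factors
$1+\sum_{\mu(\gamma)=\mu}Z^\sst_\gamma\bx^\gamma$. Reineke's inversion
formula \cite{reineke} states that
\begin{equation}\label{eq:reineke}
 Z^\sst_\gamma=\sum(-1)^{k-1}
 \LL^{\sum_{i<j}\langle\gamma_i,\gamma_j\rangle}
 Z_{\gamma_1}\cdots Z_{\gamma_k},
\end{equation}
summed over $\gamma=\gamma_1+\dots+\gamma_k$ with $\gamma_i\neq0$ and
$\mu(\gamma_1+\dots+\gamma_j)<\mu(\gamma)$ for $j<k$.

\begin{lemma}\label{lem:torus}
Let $Z'=BZ$, where all three series have constant term $1$.
\begin{enumerate}
\item If $B-1$ is supported in slopes $\leq\mu_0$, then
$Z'^{\,\sst}_\gamma=Z^\sst_\gamma$ whenever $\mu(\gamma)>\mu_0$.
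\item If $B$ is supported on types invariant under $c\mapsto c+1$, then
$Z'^{\,\sst}_\gamma=Z^\sst_\gamma$ for every generic $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product of $B$ with the factors of $Z$ of slope $\leq\mu_0$ is
supported in slopes $\leq\mu_0$, and so are its factors.
(2) An invariant type pairs to zero with every type, on both sides. So
the factors of $B$ are central, and each factor of $Z'$ is the product
of the factors of $B$ and $Z$ of the same slope. A generic $\gamma$ is
neither invariant nor a sum of two non-zero types of equal slope.
\end{proof}

\subsection{Coloured diagrams}\label{sec:diagrams}
A \emph{diagram} $\lambda$ is a finite multiset of \emph{rows} $(l,c)$,
with $l\geq1$ and $c\in\Z/m$. We list the rows as
$(l_1,c_1),(l_2,c_2),\dots$, once and for all, so that
$l_1\geq l_2\geq\cdots$ and equal rows are adjacent. A maximal set of
equal rows is a \emph{block}. A \emph{position} is a pair $(i,k)$ with
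$0\leq k\leq l_i$; it lies in column $k$ and has colour $c(i,k)=c_i+k$.
It is a \emph{box} of $\lambda$ if $k<l_i$, and then $(i,k)^+=(i,k+1)$.
Positions are ordered first by column and then by row: $(i,k)<(j,k')$ if
$k<k'$, or if $k=k'$ and $i<j$. Put
\begin{align*}
 E(\lambda)&=\#\{(i,j,k):0\leq k<l_j\leq k+l_i,\ c_j+k=c_i\},\\
 R_c(k)&=\#\{\text{boxes of colour $c$ outside column $0$}\}
   +\#\{j:l_j\leq k,\ c_j+l_j=c\},\\
 \eta_i&=R_{c_i+l_i}(l_i-1)+\#\{j<i:(l_j,c_j)=(l_i,c_i)\}.
\end{align*}
To a box $u=(i,k)$ we attach two monomials in $\LL^{\pm1}$ and variables
$z_c$:
\begin{equation}\label{eq:ab}
 a_u=\LL^{R_{c(u)+1}(k)-\eta_i-1}\prod_{k<h<l_i}z_{c_i+h},\qquad
 b_u=\LL^{R_{c(u)}(k)-\eta_i}\prod_{k\leq h<l_i}z_{c_i+h}.
\end{equation}
For boxes $u,v$ let
\[
 \epsilon(u,v)=[\,v>u^+,\ c(v)=c(u)+1\,]-[\,v>u,\ c(v)=c(u)\,],
\]
where a bracket is $1$ if its conditions hold and $0$ otherwise. Given
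multiplicities $n_x=(n_{c,x,j})_{c,j}$, define
\begin{equation}\label{eq:H}
 H_\lambda(n_x)=\sum_\sigma\
 \prod_{\sigma(u)>\sigma(v)}\LL^{-\epsilon(u,v)}
 \prod_{\sigma(u)>\sigma(u^+)}a_u .
\end{equation}
Here $\sigma$ runs over the labellings of the boxes in which $n_{c,x,j}$
boxes of colour $c$ have label $j$, and in the last product $u^+$ must
be a box.

With further variables $\omega_1,\dots,\omega_g$ let
\begin{gather}
 f(y)=\prod_{k=1}^g(1-\omega_k^{-1}y),\qquad G(y)=\frac{f(y)}{1-y},\qquad
 G^\vee(y)=\frac{\prod_k(1-\omega_ky)}{1-y},\notag\\
 \label{eq:Omega}
 \Omega_\lambda=\LL^{(g-1)E(\lambda)}\prod_{u\in\lambda}G^\vee(a_u)G(b_u).
\end{gather}
This is a power series in the $z_c$: if $a_u$ involves no $z_c$, it is a
negative power of $\LL$. Let $\Omega_\gamma$ be the coefficient of
$\prod z_c^{d_c}$ in $\sum_\lambda\Omega_\lambda\prod_xH_\lambda(n_x)$,
where $\lambda$ has $r_c$ boxes of colour $c$, and let
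$\Omega=\sum\Omega_\gamma\bx^\gamma$. For $m=2$, $\LL=t^2$ and
$\omega_k=-t$ we recover \eqref{eq:intro}.

\begin{remark}
These definitions also make sense for $m=1$. After reversing each block
one has $a_u=\LL^{-\mathrm{arm}-1}z^{\mathrm{leg}}$ and
$b_u=\LL^{-\mathrm{arm}}z^{\mathrm{leg}+1}$, with legs measured along
our rows, and \eqref{eq:Omega} is the product in \cite{mellit1}.
\end{remark}

\section{Truncations and their comparison}\label{sec:trunc}

In Sections~\ref{sec:trunc}--\ref{sec:count} the ground field is finite,
with $\LL$ elements, and $\omega_k$, $\LL/\omega_k$ are the Weil numbers
of $X$. Thus the zeta function of $X$ is
\begin{equation}\label{eq:zeta}
 \zeta(y)=G^\vee(y)\,G(\LL y).
\end{equation}
We fix a character $\psi\colon\Pic(X)\to\C^*$ of finite order $e$ with
$\psi(\mathcal O(x))=1$ for $x\in D$, and write $\psi(E)=\psi(\det E)$.
The restriction of $\psi$ to $\Pic^0(X)$ also has order $e$. For
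Theorem~A only $\psi=1$ is needed. The \emph{mass} of a groupoid is the
sum of $1/|\Aut|$ over its isomorphism classes.

A \emph{constant} will mean a number depending only on $g$, $m$, $n$,
$|D|$ and the weights; in particular it does not depend on the field. A
series is \emph{bounded} if the $|d_c|$ are bounded by a constant on its
support. We write $\mu_{\min}$ and $\mu_{\max}$ for the extreme
Harder--Narasimhan slopes of the underlying plain vector bundle, with
$\mu_{\min}(0)=\infty$ and $\mu_{\max}(0)=-\infty$.

\subsection{Truncations}
For a function $F$ on graded parabolic bundles put
\[
 Z(F)=\sum_E\frac{\psi(E)F(E)}{|\Aut E|}\,\bx^{\gamma(E)}.
\]
Let $\nu_{\mathrm{all}}(E)$ be the number of maps
$\theta\in H^0(\cH^1(E,E))$, and let $\nu_\nil(E)$ be the number of
nilpotent ones. We write $\nu$ for either function.

Let $\kappa=2g+|D|$ and suppose that
$\mu_{\min}(E')-\mu_{\max}(E'')>\kappa$. Then
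$H^0(\cH^k(E',E''))=0$ and $H^1(\cH^k(E'',E'))=0$ for all $k$. So every
extension of $E''$ by $E'$ splits and, if $\gamma'$, $\gamma''$ are the
types,
\begin{equation}\label{eq:gap}
\begin{aligned}
 \nu(E'\oplus E'')&=\LL^{\chi_1(\gamma'',\gamma')}\nu(E'')\,\nu(E'),\\
 |\Aut(E'\oplus E'')|&=\LL^{\chi_0(\gamma'',\gamma')}|\Aut E''|\,|\Aut E'|.
\end{aligned}
\end{equation}

\begin{definition}
A \emph{truncation} of $\nu$ is a function $F$ with $F(0)=1$ for which
there is a constant $C\geq\kappa$ such that:
\begin{itemize}
\item[(T1)] $F(E)=0$ if $\mu_{\min}(E)<-C$;
\item[(T2)] $F(E'\oplus E'')=\LL^{\chi_1(\gamma'',\gamma')}F(E'')\,\nu(E')$
whenever $\mu_{\min}(E')$ is greater than
$s(E''):=\max\{\mu_{\max}(E''),0\}+C$.
\end{itemize}
\end{definition}

For example, if $s\geq0$ is bounded by a constant, the function
$\nu^{>s}$ which equals $\nu$ where $\mu_{\min}>s$ and vanishes elsewhere
is a truncation.

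\begin{proposition}\label{prop:compare}
If $F_1$ and $F_2$ are truncations of $\nu$, then $Z(F_1)=B\,Z(F_2)$
with $B$ bounded.
\end{proposition}

\begin{proof}
Choose one $C$ for both. Given $E$, let $E'$ be the largest step of the
Harder--Narasimhan filtration of the underlying bundle such that
$\mu_{\min}(E')>s(E/E')$. It is graded, and $E\cong E'\oplus E/E'$. Call
$E$ \emph{small} if $E'=0$; then $\mu_{\max}(E)\leq nC$. The assignment
$E\mapsto(E/E',E')$ is a bijection onto the pairs $(E'',E')$ with $E''$
small and $\mu_{\min}(E')>s(E'')$. By (T2) and \eqref{eq:gap},
\begin{equation}\label{eq:difference}
 Z(F_1)-Z(F_2)=\sum_{E''\neq0\text{ small}}
 \psi(E'')\frac{F_1(E'')-F_2(E'')}{|\Aut E''|}\,
 \bx^{\gamma(E'')}\,Z(\nu^{>s(E'')}).
\end{equation}
By (T1) the types $\gamma(E'')$ which contribute are bounded.

We now prove the proposition modulo terms of rank $>r$, for all pairs of
truncations, by induction on $r$. The case $r=0$ is trivial. On the
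right of \eqref{eq:difference} only the terms of rank $<r$ of
$Z(\nu^{>s(E'')})$ matter. By induction we may therefore replace each of
these series by a bounded series times $Z(F_2)$.
\end{proof}

\subsection{Truncation by stability}
By Serre duality, $\nu_{\mathrm{all}}(E)$ is $\LL^{\chi_1(\gamma,\gamma)}$
times the number of Higgs fields on $E$. Let $F_{\mathrm{st}}(E)$ be
$\LL^{\chi_1(\gamma,\gamma)}$ times the number of $\varphi$ for which all
Harder--Narasimhan slopes of the cyclic Higgs bundle $(E,\varphi)$ are
$\geq0$.

\begin{lemma}\label{lem:stab}
The function $F_{\mathrm{st}}$ is a truncation of $\nu_{\mathrm{all}}$.
For $\mu(\gamma)\geq0$,
\[
 Z(F_{\mathrm{st}})^\sst_\gamma=\LL^{\chi_1(\gamma,\gamma)}
 \sum_{\cE\text{ semistable of type }\gamma}\frac{\psi(E)}{|\Aut\cE|}.
\]
\end{lemma}

\begin{proof}
Suppose $\mu_{\min}(E)<-|D|-n\kappa$. Then the underlying bundle has a
non-zero Harder--Narasimhan quotient $E''=E/E'$ with
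$\mu_{\max}(E'')<-|D|$ and $\mu_{\min}(E')-\mu_{\max}(E'')>\kappa$.
Every $\varphi$ preserves $E'$, and $E''$ has negative parabolic slope.
This proves (T1).

In the situation of (T2) every $\varphi$ is triangular, and there are
$\LL^{-\chi_1(\gamma',\gamma'')}$ choices for its off-diagonal part. All
quotients of $E'$ have positive slope. So the Harder--Narasimhan slopes
of $(E,\varphi)$ are $\geq0$ if and only if those of $(E'',\varphi'')$
are. Expanding $\chi_1(\gamma,\gamma)$ gives (T2).

If all Harder--Narasimhan slopes of $\cE'$ exceed those of $\cE''$, then
$\HH^2(C^\bullet(\cE'',\cE'))=0$, because shifting the colours does not
change slopes. The extensions of $\cE''$ by $\cE'$ then have mass
$\LL^{-\chi_0(\gamma'',\gamma')-\chi_1(\gamma',\gamma'')}$. After the
normalization by $\LL^{\chi_1}$ this becomes
$\LL^{\langle\gamma'',\gamma'\rangle}$. Hence the Harder--Narasimhan
filtration realizes the factorization of $Z(F_{\mathrm{st}})$ by slopes.
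\end{proof}

\begin{proposition}\label{prop:any}
Let $F$ be any truncation of $\nu_\nil$. If $\gamma$ is generic and
$\mu(\gamma)$ exceeds a suitable constant, then
$Z(F)^\sst_\gamma=Z(F_{\mathrm{st}})^\sst_\gamma$.
\end{proposition}

\begin{proof}
By Fitting's lemma a pair $(E,\theta)$ is canonically the direct sum of
a nilpotent pair and a pair in which $\theta$ is an isomorphism of
parabolic bundles. The type of the latter is invariant under
$c\mapsto c+1$. So $Z(\nu_{\mathrm{all}}^{>0})=B\,Z(\nu_\nil^{>0})$ with
$B$ as in Lemma~\ref{lem:torus}(2). Now compare $F_{\mathrm{st}}$ with
$\nu_{\mathrm{all}}^{>0}$, and $F$ with $\nu_\nil^{>0}$, using
Proposition~\ref{prop:compare} and Lemma~\ref{lem:torus}(1).
\end{proof}

\section{A cut-off function with product constant term}\label{sec:cutoff}

In this section bundles have neither grading nor parabolic structure.

\subsection{Spherical functions}
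For $\rho=(\rho_1,\dots,\rho_s)$ and $\delta\in\Z^s$, let
$\Fl(\rho,\delta)$ be the groupoid of flags of vector bundles
$T=T^1\supset\dots\supset T^{s+1}=0$ in which $B_a=T^a/T^{a+1}$ has rank
$\rho_a$ and degree $\delta_a$. Its mass is
$\LL^{-\sum_{a<b}\chi(B_a,B_b)}\prod_av_{\rho_a}$. Here $v_r$ is the
mass of the bundles of rank $r$ and given degree. By Siegel's formula
and \eqref{eq:zeta},
\begin{equation}\label{eq:siegel}
\begin{aligned}
 v_r&=\frac{|\Pic^0(X)|}{\LL-1}\,\LL^{(g-1)(r^2-1)}
   \prod_{h=2}^r\zeta(\LL^{-h})\\
 &=\LL^{(g-1)r^2}f(1)\prod_{h=1}^rG^\vee(\LL^{-h})
   \prod_{h=1}^{r-1}G(\LL^{-h}).
\end{aligned}
\end{equation}

The \emph{constant term} $\widehat\phi(w_1,\dots,w_r)$ of a function
$\phi$ on bundles of rank $r$ is the series whose coefficient of
$w^d$ is the average of $\phi$ over $\Fl(1^r,d)$. Let $\Eis(w^d)$ be the
function which counts the full flags of degrees $d$ in a bundle, and
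extend $\Eis$ linearly. A function is \emph{spherical} if, in each rank
and degree, it is $\Eis(P)$ for a Laurent polynomial $P$. We shall only
use functions on whose support $\mu_{\min}$ is bounded below. They form
an associative algebra under the Hall product
\[
 (\phi*\phi')(T)=\sum_{\text{subbundles }U\subset T}\phi(T/U)\,\phi'(U),
\]
and the spherical ones form a subalgebra.

Put $y_i=\LL^{i-r}w_i$. Let $\Sym$ denote the sum over all permutations
of the $y_i$, and put
$\Delta=\prod_{i<j}(y_j/y_i)^{1-g}\zeta(y_j/y_i)$. Rational functions are
expanded in the $y_i$ and in the ratios $y_i/y_j$ with $i<j$. We need
three known facts.
\begin{itemize}
\item[(S1)] The average of a spherical function over the full flags with
given line bundle quotients depends only on their degrees. A spherical
function with zero constant term is zero \cite[Section~1.9]{sv}.
\item[(S2)] The constant term of $\Eis(P)$ is $\Delta^{-1}\Sym(P\Delta)$.
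This is the Gindikin--Karpelevich formula \cite[Section~1.9]{sv}; the
powers of $\LL$ in the $y_i$ account for the twist of the product used
there.
\item[(S3)] The characteristic function $\one^+$ of the bundles with
$\mu_{\min}\geq0$ is spherical. Indeed, this is true of every
Harder--Narasimhan stratum \cite[Theorem~3.1]{schiffmannHN}.
\end{itemize}

\subsection{Construction}
We call $X$ \emph{good} if the $\omega_k$ have been chosen so that no
non-empty product of the numbers $\LL^{-1},\omega_1,\dots,\omega_g$,
with repetitions allowed, is $1$. An ordinary curve is good over every
finite extension of the ground field. To see this, take for the
$\omega_k$ the Weil numbers which are units at a prime above the
characteristic. A product equal to $1$ then contains no factor
$\LL^{-1}$, and so has absolute value $>1$, which is absurd. Until the
end of Section~\ref{sec:count} we assume that $X$ is good.

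Let $Q(y)=G(\LL y)/G(y)$ and
\begin{equation}\label{eq:Lambda}
 \Lambda_r=f(1)^{-r}\prod_{i=1}^rG(y_i)\prod_{i<j}Q(y_i/y_j).
\end{equation}

\begin{theorem}\label{thm:cutoff}
There are a spherical function $\ell$ on bundles of rank $\leq n$, with
$\ell(0)=1$, and a constant $C$ such that:
\begin{enumerate}
\item the constant term of $\ell$ in rank $r$ is $\Lambda_r$;
\item $\ell(T)=0$ if $\mu_{\min}(T)<-C$;
\item $\ell(T)=\ell(T/T')$ for every subbundle $T'\subset T$ with
$\mu_{\min}(T')>C$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: definition of $\ell$.} The functional equation of $\zeta$
gives
\[
 Q(y)\,y^{g-1}\zeta(1/y)=\LL^{g-1}y^{1-g}\,
 \frac{\prod_k(1-\omega_ky/\LL)(1-\LL y/\omega_k)}{(1-y/\LL)(1-\LL y)},
\]
which is invariant under $y\mapsto1/y$. So $\Lambda_r\Delta$ is symmetric.

Let $\Pi=\prod_{i<j}(1-\LL y_i/y_j)f(y_i/y_j)$. We claim that the
permutations of $\Pi$ have no common zero in the torus. Given a point
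$(y_1,\dots,y_r)$, draw an arrow $i\to j$ whenever
$y_i/y_j\in\{\LL^{-1},\omega_1,\dots,\omega_g\}$. Since $X$ is good there
are no oriented cycles. We can thus renumber the coordinates so that all
arrows go from larger to smaller indices, and then $\Pi\neq0$.

By the Nullstellensatz $1=\sum_\pi\pi(\Pi)h_\pi$ for some Laurent
polynomials $h_\pi$. Then $h=\frac1{r!}\sum_\pi\pi^{-1}(h_\pi)$ satisfies
$\Sym(\Pi h)=1$. The same argument works with $\LL$ and the $\omega_k$
as variables, once we invert $1-M$ for each of the finitely many
non-empty products $M$ of at most $r$ factors $\LL^{-1},\omega_k$. So
the exponents in $h$ can be bounded by a constant.

Define $\ell=\Eis(\Pi h\Lambda_r)$ in rank $r$. The series
$\Pi h\Lambda_r$ is a Laurent polynomial times $\prod_i(1-y_i)^{-1}$.
It is therefore a Laurent polynomial in each degree, and all its
exponents are at least some constant $-C_0$. A bundle filtered by line
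bundles of degree $\geq-C_0$ has $\mu_{\min}\geq-C_0$, which gives (2).
By (S2) the constant term of $\ell$ is $\Lambda_r\Sym(\Pi h)=\Lambda_r$,
which gives (1).

\emph{Step 2: the constant term stabilizes.} Note that $y_r=w_r$. In the
series $(1-w_r)\Lambda_r$, the coefficient of each monomial in
$w_1,\dots,w_{r-1}$ is a Laurent polynomial in $w_r$ of degree at most
$g$. Since $Q(y)G(y)=G(\LL y)$, its value at $w_r=1$ is the
corresponding coefficient of $\Lambda_{r-1}$. Hence
\begin{equation}\label{eq:stabilize}
 [w_1^{d_1}\cdots w_r^{d_r}]\Lambda_r=
 [w_1^{d_1}\cdots w_{r-1}^{d_{r-1}}]\Lambda_{r-1}
 \qquad\text{for }d_r\geq g.
\end{equation}

\emph{Step 3: proof of (3).} Write $\ell=\beta*\one^+$. By (S3) the
function $\beta$ is spherical, and it is supported where
$\mu_{\min}\geq-C_0$. We make the following observation.
\begin{itemize}
\item[($*$)] Let $\phi$ be supported where $\mu_{\max}\leq C$, with
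$C\geq0$, and let $T'\subset T$ be a subbundle with $\mu_{\min}(T')>C$.
Then $(\phi*\one^+)(T)=(\phi*\one^+)(T/T')$.
\end{itemize}
Indeed, $\phi(T/U)\neq0$ forces $T'\subset U$, and then
$\one^+(U)=\one^+(U/T')$. So it suffices to show that $\mu_{\max}$ is
bounded by a constant on the support of $\beta$. In view of the bound on
$\mu_{\min}$, it is enough to bound the degree.

Suppose that $\mu_{\max}\leq C$ on the support of the part $\beta_{<r}$
of rank $<r$, where $C\geq g$. In rank $r$ we have
$\beta=\ell-\beta_{<r}*\one^+$. If $T$ has rank $r$ and contains a line
subbundle $L$ of degree $>C$, then ($*$) gives
$\beta(T)=\ell(T)-\ell(T/L)$. By \eqref{eq:stabilize}, the constant term
of $\beta$ in rank $r$ involves only powers $w_r^{d_r}$ with
$d_r\leq C$.

Let $\beta_{r,d}=\Eis(P)$ be the part of rank $r$ and degree $d$. The
function $\Theta=\Delta\prod_{i\neq j}(1-y_i/y_j)(1-\LL y_i/y_j)$ is a
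Laurent polynomial of degree zero, and (S2) gives
$\widehat\beta_{r,d}\,\Theta=\Sym(P\Theta)$. This is a symmetric Laurent
polynomial, homogeneous of degree $d$, in which the exponent of $y_r$ is
at most a constant $C'$. By symmetry the same holds for every $y_i$, so
it vanishes if $d>rC'$. By (S1), $\beta_{r,d}=0$ for $d>rC'$. This
completes the induction.
\end{proof}

\subsection{Partial flags}
We pass from full flags to partial ones by the residue method of Harder
\cite{harder}, as in \cite{schiffmann}. Let
$\rho_1+\dots+\rho_s=r$, and divide $\{1,\dots,r\}$ into consecutive
blocks of these sizes. Let $a(i)$ be the block containing $i$.

\begin{proposition}\label{prop:partial}
Let $l_1,\dots,l_s$ be integers. The series
\[
 \sum_\delta\sum_{T^\bullet\in\Fl(\rho,\delta)}
 \frac{\ell(T)}{|\Aut T^\bullet|}\,
 \LL^{\sum_{a<b}\chi(B_a,B_b)}\prod_a\psi(B_a)^{l_a}W_a^{\delta_a}
\]
vanishes unless $e$ divides every $l_a$. In that case it equals
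\[
 \prod_a\Bigl(\LL^{(g-1)\rho_a^2}\prod_{h=1}^{\rho_a}G^\vee(\LL^{-h})\Bigr)
 \prod_iG(y_i)\prod_{a(i)<a(j)}Q(y_i/y_j),
 \qquad y_i=\LL^{i-r}W_{a(i)}.
\]
\end{proposition}

\begin{proof}
The coefficient of $W^\delta$ is $\prod_av_{\rho_a}$ times the average
$A(\delta)$ of $\ell(T)\prod_a\psi(B_a)^{l_a}$ over $\Fl(\rho,\delta)$.
By Theorem~\ref{thm:cutoff}(2) only finitely many flags contribute to it.

Let $B$ have rank $h\geq2$. For large $d$ there are
$v_1(\LL^{\chi(B,L)}-1)$ non-zero maps from $B$ to line bundles $L$ of
degree $d$, up to isomorphism. The generating series of these numbers is
$\zeta$ times that of the surjective maps. So the number of line
quotients of degree $d$ is asymptotic to
$v_1\LL^{\chi(B,L)}/\zeta(\LL^{-h})$. Apply this again to the kernels,
and compare with \eqref{eq:siegel}. We find that the number of full
flags of degrees $(d_1,\dots,d_h)$ in $B$, divided by the mass of
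$\Fl(1^h,d)$, has iterated limit $1/v_h$ as $d_{h-1},\dots,d_1$ tend to
$\infty$ in turn. This limit does not depend on $B$.

It follows that $A(\delta)$ is an iterated limit of averages of the same
function over $\Fl(1^r,d)$. Here the partial sums $d_1+\dots+d_j$ are
fixed by $\delta$ when $j$ ends a block, and tend to $\infty$ for the
other $j$, which we call inner. If some $\psi^{l_a}$ is non-trivial,
these averages vanish by (S1). Otherwise they are coefficients of
$\Lambda_r$.

Write $\Lambda_r$ as a power series in $x_j=w_j/w_{j+1}$ and $x_r=w_r$,
so that the exponent of $x_j$ is $d_1+\dots+d_j$. The coefficient of a
fixed monomial in the non-inner $x_j$ is a polynomial in the inner ones,
times the product of the $Q(y_i/y_j)$ with $i<j$ in the same block.
After multiplication by $\prod_{j\text{ inner}}(1-x_j)$ it is
holomorphic on a polydisc of radius $>1$. The limit is therefore the
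value of this function at $x_j=1$, that is, at $w_i=W_{a(i)}$.

At this point $y_i/y_j=\LL^{i-j}$ within a block, and the factor
$1-x_j$ replaces the pole $G(1)$ by $f(1)$. So for fixed $j$ the product
over $i$ telescopes. Together with $f(1)^{-\rho_a}$, the block $a$
contributes $f(1)^{-1}\prod_{h=1}^{\rho_a-1}G(\LL^{-h})^{-1}$.
Multiplying by \eqref{eq:siegel} gives the result.
\end{proof}

\section{Counting nilpotent maps}\label{sec:count}

\subsection{Truncation by the top}
Let $\theta\in H^0(\cH^1(E,E))$ be nilpotent. Let $E^{(k)}$ be the
saturation of $\theta^kE$ and put $T_k=E^{(k)}/E^{(k+1)}$. Then $\theta$
induces generically surjective maps $T_k\to T_{k+1}$. The \emph{top} of
$(E,\theta)$ is the graded vector bundle $T$ underlying $T_0$. We let
$\ell(T)$ be the product of the values of $\ell$ on its colour
components, and define
\[
 F_\ell(E)=\sum_{\theta\text{ nilpotent}}\ell(\text{top of }(E,\theta)).
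\]

\begin{lemma}\label{lem:top}
The function $F_\ell$ is a truncation of $\nu_\nil$.
\end{lemma}

\begin{proof}
Each $T_k$ receives a generically surjective map from $T$. So
$\mu_{\min}(E)\geq\mu_{\min}(T)$, and Theorem~\ref{thm:cutoff}(2) gives
(T1). In the situation of (T2) the map $\theta$ is triangular. The top
of $E$ surjects onto the top of $E''$, and the kernel $T'$ is
generically spanned by the image of $E'$. Hence
$\mu_{\min}(T')\geq\mu_{\min}(E')$. By Theorem~\ref{thm:cutoff}(3),
$\ell$ takes the same value on the two tops, which gives (T2).
\end{proof}

\subsection{Pairs with a given top}
The Jordan blocks of $\theta$ at the generic point of $X$ define a
diagram $\lambda$: a row $(l,c)$ is a Jordan block of size $l$ generated
in colour $c$. The kernels of the maps $T\to T_k$ define a flag in each
colour component of $T$. Its subquotients $B_a$ correspond to the blocks
of $\lambda$ which begin with that colour, with the longest rows giving
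the first quotient.

Fix $\lambda$ and such a flagged bundle $T$. Choose a graded full flag
$T=T^1\supset T^2\supset\cdots$ which refines the kernels, and whose
quotient $L_i=T^i/T^{i+1}$ has colour $c_i$. Put
\begin{gather*}
 w_i=\LL^{\#\{j>i\,:\,c_j=c_i\}}\,b_{(i,0)},\\
 S(T)=\prod_{i<j,\ c_i=c_j}\LL^{\chi(L_i,L_j)}
 \prod_i\psi(L_i)^{l_i}\,w_i^{\deg L_i}.
\end{gather*}
Let $\zeta(\psi^h,y)=\sum\psi(\mathcal O(A))^hy^{\deg A}$, summed over the
effective divisors $A$.

\begin{lemma}\label{lem:fibre}
Consider the groupoid of pairs $(E,\theta)$ with diagram $\lambda$ and
multiplicities $n_x$, together with an isomorphism of the flagged top
with $T$. Its mass, weighted by $\psi(E)\prod z_c^{\deg E_c}$, is
\[
 \LL^{(1-g)\sum_{u,v}\epsilon(u,v)}\;S(T)
 \prod_{u=(i,k),\ k+1<l_i}\zeta(\psi^{l_i-k-1},a_u)
 \prod_{x\in D}H_\lambda(n_x).
\]
\end{lemma}

\begin{proof}
The full flag of $T$ induces one in each $T_k$, with parabolic line
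bundles $L_{(i,k)}$ as quotients, one for each box in column $k$. The
map $\theta$ induces non-zero maps $L_u\to L_{u^+}$ along the rows. Let
$\alpha_{x,\sigma_x(u)}$ be the weight of $L_u$ at $x$. We fix the
labellings $\sigma_x$ and rebuild $(E,\theta)$ in four steps.

(a) \emph{The parabolic structure on $T$.} The filtrations at $x$ which
induce the labels $\sigma_x(i,0)$ form a Schubert cell. Its dimension is
the number of pairs $i<j$ with $c_i=c_j$ and
$\sigma_x(i,0)>\sigma_x(j,0)$.

(b) \emph{The rows.} Given $L_u$, a non-zero parabolic map
$L_u\to L_{u^+}$ is the same as an effective divisor $A_u$ containing
the points $x$ with $\sigma_x(u)>\sigma_x(u^+)$.

In the next two steps we solve an extension problem. It is solvable
locally, and its solutions form a torsor under a two-term complex
$\mathcal A\to\mathcal B$ of vector bundles whose differential is
generically surjective. Then $\HH^2=0$. So solutions exist, and their
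mass is $|\HH^1|/|\HH^0|=\LL^{\chi(\mathcal B)-\chi(\mathcal A)}$.

(c) \emph{The maps $T_k\to T_{k+1}$, for increasing $k$.} Let $T_k^{<i}$
and $T_k^{\leq i}$ be the quotients of $T_k$ made of the indicated rows.
Suppose that $v=(i,k+1)$ is a box and that $T_k$ and
$T_k^{<i}\to T_{k+1}^{<i}$ are given. We must choose an extension
$T_{k+1}^{\leq i}$ of $T_{k+1}^{<i}$ by $L_v$, and a lift
$T_k^{\leq i}\to T_{k+1}^{\leq i}$ which restricts to the given map
$L_{(i,k)}\to L_v$. The complex is
\[
 \cH^0(T_{k+1}^{<i},L_v)\longrightarrow\cH^1(T_k^{<i},L_v).
\]
Its differential is generically an isomorphism, since the earlier rows
are at least as long as row $i$.

(d) \emph{The bundles $E^{(k)}$, for decreasing $k$.} We must choose an
extension $E^{(k)}$ of $T_k$ by $E^{(k+1)}$, and extend $\theta$ to a map
$E^{(k)}\to E^{(k+1)}$ which induces the given $T_k\to T_{k+1}$. The
complex is
\[
 \cH^0(T_k,E^{(k+1)})\longrightarrow\cH^1(T_k,E^{(k+2)}).
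\]
Its differential is generically surjective, because
$\theta\colon E^{(k+1)}\to E^{(k+2)}$ is.

Any such choices give a pair with diagram $\lambda$ and flagged top $T$.
Write $d_u=\deg L_u$. Steps (c) and (d) contribute $\LL$ to the power
\[
 \sum\epsilon(u,v)\bigl(1-g+d_v-d_u-\#\{x:\sigma_x(u)>\sigma_x(v)\}\bigr),
\]
summed over the pairs of boxes which are not both in column $0$.
Including step (a), we may sum over all pairs, provided that we multiply
by the first product in $S(T)$. The terms $1-g$ give the power of $\LL$
in the statement, and the terms involving $\sigma_x$ give the first
product in \eqref{eq:H}.

It remains to treat the terms linear in the degrees. For a position $o$
of colour $c$ put
\[
 \eta(o)=\#\{v\in\lambda:v^+<o,\ c(v^+)=c\}+\#\{v\in\lambda:v>o,\ c(v)=c\}.
\]
Since $v<u$ if and only if $v^+<u^+$, the coefficient of $d_u$ is
$\sum_v(\epsilon(v,u)-\epsilon(u,v))=\eta(u)-\eta(u^+)$. Raising by one
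the degrees of $L_{(i,k)},\dots,L_{(i,l_i-1)}$ therefore multiplies the
weighted mass by
\begin{equation}\label{eq:tail}
 \LL^{\eta(i,k)-\eta(i,l_i)}\prod_{k\leq h<l_i}z_{c_i+h}.
\end{equation}
The positions $v^+$ are the boxes outside column $0$ and the ends
$(j,l_j)$. In each column the ends come after the boxes. Hence
\begin{gather*}
 \eta(i,0)=R_{c_i}(0)+\#\{j>i:c_j=c_i\},\qquad\eta(i,l_i)=\eta_i,\\
 \eta(i,k)=R_{c_i+k}(k-1)-1\quad\text{for }0<k<l_i.
\end{gather*}
So \eqref{eq:tail} equals $w_i$ for $k=0$, and $a_{(i,k-1)}$ for $k>0$.
The top thus contributes the second product in $S(T)$. For $u=(i,k)$ the
divisor $A_u$ has weight
$\psi(\mathcal O(A_u))^{l_i-k-1}a_u^{\deg A_u}$. Summing over $A_u$ gives
$\zeta(\psi^{l_i-k-1},a_u)$, times a factor $a_u$ for each $x$ with
$\sigma_x(u)>\sigma_x(u^+)$. Summing over the $\sigma_x$ gives
$\prod_xH_\lambda(n_x)$.
\end{proof}

\subsection{The product formula}
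Put $\Omega^\psi_\lambda=0$ unless $e$ divides every $l_i$, and
otherwise
\begin{equation}\label{eq:twisted}
 \Omega^\psi_\lambda=\Omega_\lambda
 \prod_{u=(i,k),\ e\nmid k+1}\frac{\zeta(\psi^{-k-1},a_u)}{\zeta(a_u)}.
\end{equation}
Let $\Omega^\psi$ be the series formed from the $\Omega^\psi_\lambda$ as
$\Omega$ is formed from the $\Omega_\lambda$.

\begin{theorem}\label{thm:product}
We have $Z(F_\ell)=\Omega^\psi$.
\end{theorem}

\begin{proof}
Fix $\lambda$. We must multiply the formula of Lemma~\ref{lem:fibre} by
$\ell(T)/|\Aut T|$ and sum over the flagged tops $T$. In a block of
$\rho$ rows beginning with row $j$ we have
\[
 b_{(j+h,0)}=\LL^{-h}b_{(j,0)},\qquad w_{j+h}=\LL^{-2h}w_j
 \qquad(0\leq h<\rho).
\]
So the factors of $S(T)$ which involve only this block multiply to
\[
 \LL^{(1-g)\rho(\rho-1)/2}\,\psi(B)^{l_j}\,W^{\deg B},
 \qquad W=\LL^{1-\rho}w_j,
\]
where $B$ is the corresponding subquotient of $T$. Hence
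Proposition~\ref{prop:partial} applies to each colour of $T$. The
substitution is legitimate because each $W_a$, and each ratio
$W_a/W_{a+1}$, is a non-constant monomial in the $z_c$. In each block
the values $y_i$ are the monomials $b_{(i,0)}$ in reverse order.

The sum is zero unless $e$ divides every $l_i$. Assume that it does, and
set aside the ratios in \eqref{eq:twisted}. Apart from the $H_\lambda$,
the remaining factors are as follows.

The factors $G(y_i)$ give $G(b_u)$ for the first box $u$ of each row.
The factors $G^\vee(\LL^{-h})$ give $G^\vee(a_u)$ for the last box $u$
of each row, by \eqref{eq:ab}.

Let $v=u^+=(i,k)$ be a box with $k\geq1$, and let $\rho\geq0$ be the
number of rows equal to $(k,c_i)$. Then
$R_{c(v)}(k)=R_{c(v)}(k-1)+\rho$, so that $b_v=\LL^{\rho+1}a_u$. If
$\rho>0$ and $j$ is the first of these rows, then
$\eta_j=R_{c(v)}(k-1)$, so that $b_{(i,0)}/b_{(j,0)}=\LL a_u$. We combine
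$\zeta(a_u)$ with the factors $Q(b_{(i,0)}/b_{(j+h,0)})$ and use
\eqref{eq:zeta}:
\[
 \zeta(a_u)\prod_{h=0}^{\rho-1}Q(\LL^{h+1}a_u)
 =G^\vee(a_u)\,G(\LL^{\rho+1}a_u)=G^\vee(a_u)\,G(b_v).
\]
Each factor $Q$ is used exactly once. We have now obtained
$\prod_uG^\vee(a_u)G(b_u)$.

What is left is $\LL^{g-1}$ to the power
$-\sum\epsilon(u,v)+\sum_{\text{blocks}}\rho(\rho+1)/2$. As $u$ runs
along row $i$, the sum $-\sum\epsilon(u,v)$ telescopes to
\[
 \#\{v>(i,0):c(v)=c_i\}-\#\{v>(i,l_i):c(v)=c_i+l_i\}.
\]
This is the number of boxes $(j,k)>(i,0)$ of colour $c_i$ with
$l_j\leq k+l_i$. The triples $(i,j,k)$ counted by $E(\lambda)$ which are
missing have $k=0$ and $j\leq i$ in the same block. There are
$\sum\rho(\rho+1)/2$ of them, so the exponent is $E(\lambda)$.
\end{proof}

\section{Betti numbers of moduli spaces}\label{sec:betti}

We return to the complex numbers, and put $\LL=t^2$ and $\omega_k=-t$ in
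the definitions of Section~\ref{sec:basic}. Let $\Omega^{(e)}$ be the
series formed from the terms
\[
 \Omega^{(e)}_\lambda=\Omega_\lambda\prod_{u=(i,k),\ e\nmid k+1}
 \frac{(1-a_u)(1-t^2a_u)}{(1+ta_u)^2},
\]
where $\lambda$ runs over the diagrams whose row lengths are divisible
by $e$. Thus $\Omega^{(1)}=\Omega$.

\begin{theorem}\label{thm:main}
Let $m\geq2$ and let $\gamma$ be a generic type of rank $n$. If
$\mu(\gamma)+N$ exceeds a constant depending only on $g$, $m$, $n$,
$|D|$ and the weights, then
\begin{align*}
 P_c(\cM_\gamma)&=(t^2-1)\,t^{-2\chi_1(\gamma,\gamma)}\,
   \Omega^\sst_{\gamma(N)},\\
 P_c(\cM^0_\gamma)&=\frac{(t^2-1)\,t^{-2\chi_1(\gamma,\gamma)}}{(1+t)^{2g}}
   \sum_{e\mid n}J_{2g}(e)\,(\Omega^{(e)})^\sst_{\gamma(N)}.
\end{align*}
\end{theorem}

\begin{proof}
Fix $x_0\in D$ and use it to identify the components of $\Pic(X)$ with
$\Jac(X)$. Tensor product gives a Galois covering
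$\cM^0_\gamma\times\Jac(X)\to\cM_\gamma$ with group $\Jac(X)[n]$. It is
the pull-back by $\det$ of multiplication by $n$. Each character $\xi$
of $\Jac(X)[n]$ gives a local system $\mathcal L_\xi$ of rank one on
$\cM_\gamma$, and
\[
 (1+t)^{2g}P_c(\cM^0_\gamma)=\sum_\xi P_c(\cM_\gamma,\mathcal L_\xi).
\]
So it suffices to prove that, for $\xi$ of order $e$,
\begin{equation}\label{eq:goal}
 P_c(\cM_\gamma,\mathcal L_\xi)=(t^2-1)\,t^{-2\chi_1(\gamma,\gamma)}\,
 (\Omega^{(e)})^\sst_{\gamma(N)}.
\end{equation}

By Proposition~\ref{prop:moduli} we may take $(X,D)$ to lie over the
generic point of the moduli stack of pointed curves over $\Z$. Spread
out the curve, the fine moduli space, the covering and the
stratifications over a finitely generated subring of $\C$. Ordinary
curves are dense in moduli in every positive characteristic (see
\cite{fvdg}). We can therefore specialize to an ordinary curve over a
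finite field $\Bbbk$ without changing the dimensions of the groups
$H^i_c(\cM_\gamma,\mathcal L_\xi)$. The stratification of
$\cM^0_\gamma\times\Jac(X)$ shows that these groups are pure of weight
$i$.

Enlarge $\Bbbk$ so that $\Jac(X)[n]$ is rational and each $x-x_0$, for
$x\in D$, is divisible by $n$ in $\Jac(X)(\Bbbk)$. The trace of Frobenius
on $\mathcal L_\xi$ at $(E,\varphi)$ is then $\psi(E)$, for a character
$\psi$ of order $e$ as in Section~\ref{sec:trunc}. Tensoring with
$\mathcal O(Nx_0)$ identifies $\cM_\gamma$ with $\cM_{\gamma(N)}$ and
preserves $\psi$ and $\chi_1$. Every point has automorphism group
$\Bbbk^*$. Combining Lemma~\ref{lem:stab}, Proposition~\ref{prop:any},
Lemma~\ref{lem:top} and Theorem~\ref{thm:product}, we obtain
\begin{equation}\label{eq:points}
 \sum_{(E,\varphi)\in\cM_\gamma(\Bbbk)}\psi(E)
 =(\LL-1)\,\LL^{-\chi_1(\gamma,\gamma)}\,(\Omega^\psi)^\sst_{\gamma(N)},
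 \qquad\LL=|\Bbbk|.
\end{equation}
Our constants do not depend on the field, so this holds with the same
$N$ over every finite extension of $\Bbbk$.

For $\psi^h\neq1$ the function $\zeta(\psi^h,y)$ is a polynomial of
degree $2g-2$ whose inverse roots are Weil numbers of weight $1$.
Multiply \eqref{eq:points} by enough factors $\LL^h-1$ to clear
denominators, and apply the trace formula on the left. Over the
extension of degree $s$, each side becomes an integer combination of
$s$-th powers of fixed Weil numbers. By linear independence of
characters, the two sides agree in the group ring of the multiplicative
group of Weil numbers. Now apply the homomorphism which sends a Weil
number of weight $i$ to $(-t)^i$. It takes $\LL$ to $t^2$, $\omega_k$ to
$-t$, and a non-trivial $\zeta(\psi^h,y)$ to $(1+ty)^{2g-2}$. So it takes
$\Omega^\psi$ to $\Omega^{(e)}$. By purity it takes the left hand side
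of \eqref{eq:points} to $P_c(\cM_\gamma,\mathcal L_\xi)$. This proves
\eqref{eq:goal}.
\end{proof}

Theorems A and B follow from the case $m=2$, together with
\eqref{eq:reineke}, Theorem~\ref{thm:nah} and
Proposition~\ref{prop:torsion}.

If one of the colours is absent, a cyclic Higgs bundle is a parabolic
chain and every point of $\cM_\gamma$ is fixed by $\C^*$. By
\cite{simpson}, stable chains of slope zero are the irreducible
polarized complex variations of Hodge structure on $X\setminus D$ with
semisimple local monodromy. The type records the ranks and degrees of
the Hodge bundles and the local exponents on each of them. This gives
the following.

\begin{corollary}\label{cor:vhs}
The moduli space of complex variations of Hodge structure of a generic
type $\gamma$ is smooth and projective, with Poincar\'e polynomial
$(t^2-1)\,t^{-2\chi_1(\gamma,\gamma)}\,\Omega^\sst_{\gamma(N)}$ for large
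$N$. Here $m$ is any integer larger than the number of Hodge bundles.
\qed
\end{corollary}

\begin{example}
Let $p=q=1$ and $\mu(E_0)>\mu(E_1)$. Put $d=d_0-d_1$, and let $k_c$ be
the number of punctures at which $E_c$ has the strictly larger weight.
Write $v=(1+t)^{2g}/(t^2-1)$, and let $S_j$ be the Poincar\'e polynomial
of the $j$-th symmetric power of $X$, with $S_j=0$ for $j<0$. There are
three diagrams and one proper decomposition, and
\[
 \Omega^\sst_{\gamma(N)}=v^2+vS_{-d-k_0}+vS_{d-k_1}-t^{2(d-k_1+1-g)}v^2.
\]
The second term is zero since $d+k_0>0$. By Riemann--Roch,
\[
 P_c(\cM_\gamma)=(1+t)^{2g}\,t^{2(d+k_0+g-1)}\,S_{2g-2+k_1-d}.
\]
For $g=0$ and $d=1-k_0$ this is the Poincar\'e polynomial of
$\mathbb{P}^{k_0+k_1-3}$, in agreement with the compact components of
Deroin and Tholozan \cite{dt}.
\end{example}

\begin{example}
Let $(p,q)=(2,1)$, with trivial flags and $d_0+d_1$ prime to $3$. For
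$e=3$ the only diagram is a single row, and there are no proper
decompositions. The part of the ordinary Poincar\'e polynomial of
$\cM^0_\gamma$ on which $\Jac(X)[3]$ acts non-trivially is therefore
\[
 (3^{2g}-1)\sum_{j-i=d_0-2d_1}\binom{2g-2}{i}\binom{2g-2}{j}\,
 t^{6g-6+i+j};
\]
compare the Morse-theoretic calculation in \cite{gothen}.
\end{example}

\begin{remark}\label{rem:gn}
Let $L$ be a line bundle of degree $2g-2+k$ and let $|\alpha|<k$. Take
$D=D_0\sqcup D_1$ with $|D_c|=k$. At the points of $D_c$ give $E_c$ the
weight $\varepsilon_c\in(0,1)$ and the other bundle the weight $0$, where
$k(\varepsilon_0-\varepsilon_1)=\alpha$. The two Higgs fields are then
twisted by $K(D_0)$ and $K(D_1)$, and our stability is the
$\alpha$-stability of \cite{gn}. Tensoring $E_1$ by a square root of
$\mathcal O(D_1-D_0)$ makes the two twists equal. The slope estimate in
\cite[Section~3.5]{gn} shows that $\HH^2$ vanishes for $|\alpha|<k$ and
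every twist of this degree. As in Proposition~\ref{prop:moduli}, the
Betti numbers are therefore independent of the twist. So, when the type
is generic, Theorem~\ref{thm:main} computes the Betti numbers of the
moduli space of $\alpha$-stable $L$-twisted $\U(p,q)$-Higgs bundles.
\end{remark}

\begin{remark}
We have not tried to make the lower bound on $N$ explicit, and the sum
in Theorem~A is not free of cancellation. The theorem does not cover
non-generic classes, for which the moduli spaces may be singular. Nor
does it cover loxodromic classes, for which scaling the Higgs field no
longer preserves the moduli space.
\end{remark}

\end{document}
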